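\documentclass[a4paper,envcountsame]{llncs}
\usepackage{amsmath,amssymb,booktabs}
\newcommand{\Search}{\textsc{Search}}
\newcommand{\Visit}{\textsc{Visit}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\para}[1]{\smallskip\noindent{\em #1}}
\newcommand{\bpara}[1]{\smallskip\noindent{\bf #1}}

\begin{document}
\title{Edges in Perfect Matchings and the Canonical Partition
in $\tilde O(m\sqrt n)$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
An edge of a graph is allowed if some perfect matching contains it. Finding
all allowed edges is the first step in the structure theory of matchings. For
bipartite graphs it takes linear time once one perfect matching is known. For
general graphs with $n$ vertices and $m$ edges, the known bounds are $O(nm)$
and, with randomization, $\tilde O(n^\omega)$. Both are at least quadratic on
sparse graphs. We give a Las Vegas algorithm that finds all allowed edges in
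expected time $O(m\sqrt n\log^3 n)$. We also give a deterministic algorithm
with running time $O(m\sqrt n\log^2 n)$ that recognizes matching covered
graphs, bicritical graphs and bricks, and computes the Kotzig--Lov\'asz
canonical partition of an elementary graph. The starting point is lock-step
search, a technique developed for model checking with fairness objectives.
\end{abstract}

\section{Introduction}

In this work we show that the edges that lie in perfect matchings of a general
graph can be found polynomially faster than by one search per vertex. We
describe the problems, then the known bounds, and then the results.

\para{Allowed Edges.}
An edge is \emph{allowed} if it lies in a perfect matching. The allowed edges
divide a graph into its \emph{elementary components}, which can be matched
independently of each other. A connected graph in which every edge is allowed
is \emph{matching covered}. Ear decompositions, tight cut decompositions and
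the theory of the perfect matching polytope all begin by discarding the edges
that are not allowed~\cite{LP86}. The same task is the filtering problem for
the symmetric all-different constraint~\cite{Reg99}.

\para{The Canonical Partition.}
In a graph with a single elementary component, call $v$ and $w$ equivalent if
$v=w$ or $G-v-w$ has no perfect matching. Kotzig and Lov\'asz showed that this
is an equivalence relation (see~\cite{LP86}). Its classes form the
\emph{canonical partition}. The graph is \emph{bicritical} if all classes are
singletons, and a 3-connected bicritical graph is a \emph{brick}.

\para{Previous Results.}
One perfect matching can be found in $O(m\sqrt n)$ time~\cite{MV80,Gab17}, and
a recent preprint gives a randomized almost-linear bound~\cite{OAI26}. Given
that matching, the allowed edges of a bipartite graph follow from one
computation of strongly connected components (SCCs), see~\cite{Tas12}. In a
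general graph, linear time suffices to decide whether the matching is
unique~\cite{GKT01}. For all allowed edges and for the canonical partition,
the deterministic bound is $O(nm)$, see Carvalho and Cheriyan~\cite{CC05}.
Rabin and Vazirani~\cite{RV89} and Cheriyan~\cite{Che97} obtained Monte Carlo
algorithms with running time $\tilde O(n^\omega)$ by inverting the Tutte
matrix, where $\omega\ge2$ is the exponent of matrix multiplication. To our
knowledge it has been open whether any of these problems can be solved in
truly sub-quadratic time on sparse graphs, even the problem of recognizing
matching covered graphs.

\para{Our Contributions.}
We answer this question affirmatively (Table~\ref{tab:results}).
\begin{itemize}
\item We find all allowed edges of any graph in expected time
$O(m\sqrt n\log^3 n)$. The output is always correct.
\item We recognize elementary, matching covered and bicritical graphs and
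bricks, and compute the canonical partition of an elementary graph,
deterministically in time $O(m\sqrt n\log^2 n)$.
\end{itemize}
For $m=O(n)$ the exponent drops from $2$ to $3/2$. The bounds improve on
$O(nm)$ at every density. They improve on the algebraic algorithms for
$m\le n^{\omega-1/2-\varepsilon}$, but not for the densest graphs.

\begin{table}
\centering
\caption{Running times for general graphs.}\label{tab:results}
\begin{tabular}{@{}lllll@{}}
\toprule
Problem & Basic & Algebraic & Improved & Reference\\
\midrule
Allowed edges & $O(nm)$ & $\tilde O(n^\omega)$ &
$O(m\sqrt n\log^3 n)$ exp. & Thm.~\ref{thm:general}\\
Canonical partition & $O(nm)$ & $\tilde O(n^\omega)$ &
$O(m\sqrt n\log^2 n)$ & Cor.~\ref{cor:elem}\\
Recognition problems & $O(nm)$ & $\tilde O(n^\omega)$ &
$O(m\sqrt n\log^2 n)$ & Cor.~\ref{cor:elem}\\
\bottomrule
\end{tabular}
\end{table}

\para{Technical Contributions.}
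The overall scheme is taken from the symbolic algorithms of Chatterjee,
Henzinger, Loitzenbauer, Oraee and Toman~\cite{CHLOT18}, which build on
Henzinger and Telle~\cite{HT96}. There, many local searches advance in
lock-step, searches that collide are cancelled, and a square-root threshold
limits the number of global computations. We carry this over to matchings in
two steps.
\begin{itemize}
\item \emph{Lock-Step Search for Barriers:} We run a blossom search from every
vertex. When $\sqrt n$ searches collide, we cancel them and turn the place of
the collision into a \emph{terminal}. Every class that the searches fail to
find contains or separates terminals (Section~\ref{sec:lock}).
\item \emph{Separating Classes:} We connect the terminals by $O(\sqrt n)$ short
alternating paths. A path can cross many classes, and we find them all in
amortized near-linear time per path (Section~\ref{sec:sep}).
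\end{itemize}
We also use Edmonds' search~\cite{Edm65} and its depth-first variant due to
Gabow and Tarjan~\cite{GT91,Gab17}. Confining a local search by first finding
a path out of the sought set is an idea of Chechik et al.~\cite{CHILP17}. The
structural Lemmas~\ref{lem:classes} and~\ref{lem:heavy} are variants of results
of Kita~\cite{Kit12}, and we include proofs of the forms we need.

\section{Definitions}\label{sec:def}

\subsection{Basic Problem Definitions}

\para{Graphs and Matchings.}
Let $G=(V,E)$ be a simple graph with $n$ vertices, $m$ edges and a fixed perfect
matching $M$. The mate of $v$ is $\bar v$. For $U\subseteq V$, let $N(U)$ be the
set of neighbours of $U$ outside $U$, and let $\vol(U)$ be the sum of the
degrees in $U$. Put $\theta=\lceil\sqrt n\rceil$.

An \emph{even path} is an alternating path that starts with a non-matching edge
and ends with a matching edge, or has no edges. For $v\ne w$, the graph $G-v-w$
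has a perfect matching if and only if $G-v$ has an even path from $\bar v$
to~$w$. An edge $vw$ is allowed if and only if $G-v-w$ has a perfect matching.

\para{Elementary Components.}
These are the vertex sets of the connected components formed by the allowed
edges. The graph is \emph{elementary} if there is only one.

\para{Algorithmic Problem.}
Given $G$ and $M$, we compute the allowed edges and, if $G$ is elementary, the
canonical partition. The time to compute $M$ is within our bounds.

\subsection{Basic Concepts for the Algorithms}

The lemmas of this section are proved in Appendix~\ref{app:def}.

\para{Barriers.}
A nonempty set $Z$ is a \emph{barrier} if $G-Z$ has $|Z|$ odd components. The
number of odd components is always at most $|Z|$ and has the parity of $|Z|$.
So it suffices to exhibit $|Z|-1$ of them. Every perfect matching matches a
barrier into its odd components, one vertex into each. Thus exactly one edge
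of $M$ leaves each odd component, its \emph{base edge}, and none leaves an even
component. Let $X(Z)$ be the union of $Z$ and the odd components. No allowed
edge leaves $X(Z)$. If $z\in Z$ and $x\ne z$ is not in an odd component, then
$G-z-x$ has no perfect matching.

\para{Blossoms.}
A \emph{blossom} with \emph{base} $b$ is a set $B\ni b$ such that $M$ matches
$B\setminus\{b\}$ perfectly and $G[B]$ has an even path from $b$ to every
vertex. Then $G[B]-x$ has a perfect matching for every $x\in B$.

\begin{lemma}[One-Way Lemma]\label{lem:oneway}
Let $Z$ be a barrier.
\begin{itemize}
\item[(a)] Once an alternating path enters $Z$ by a non-matching edge, or
starts in $Z$ with a matching edge, it enters $Z$ only by non-matching edges
and enters components of $G-Z$ only by their base edges.
\item[(b)] A blossom whose base lies in a component $C$ of $G-Z$ is contained
in $C$, unless $C$ is odd and the blossom contains both ends of its base edge.
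\end{itemize}
\end{lemma}

\para{Edmonds' Search.}
$\Search(v)$ grows a tree whose levels alternate between \emph{inner} vertices
and blossoms of \emph{outer} vertices. The only child of an inner vertex $z$ is
a blossom with base $\bar z$. Initially the tree consists of $v$ and
$\{\bar v\}$. A step \emph{scans} an edge $xy$ from an outer end $x$, and each
edge is scanned at most once from each end.
\begin{itemize}
\item If $y$ is unlabelled, it becomes an inner child of the blossom of $x$,
and $\{\bar y\}$ becomes its child.
\item If $y$ lies in another blossom, the tree path between the two blossoms
is merged into one blossom.
\end{itemize}
We use the following standard facts~\cite{Edm65,Gab76}. If $z$ is an inner
ancestor of an outer vertex $x$, there is an even path from $\bar z$ to $x$
through descendants of $z$. When nothing is left to scan, the set $Z(v)$ of
inner vertices is a barrier, and its odd components are the blossoms. At that
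point $x\neq v$ is outer if and only if $G-v-x$ has a perfect matching. With
labels stored in balanced trees, the first $j$ steps and the retrieval of one
even path take $O((j+1)\log n)$ time. To search from an unmatched vertex, we
give it a pendant mate.

\para{Cores.}
For $z\in Z(v)$, let $K(z)$ be the final blossom with base $\bar z$. The
\emph{core} is the digraph on $Z(v)$ with arcs from $z$ to all of $N(K(z))$.
All its vertices are reachable from $v$. By the next lemma, $K(z)$ does not
depend on $v$.

\begin{lemma}[Cores]\label{lem:core}
Let $z\in Z(v)$.
\begin{itemize}
\item[(a)] $Z(z)$ is the set of vertices reachable from $z$ in the core, and
they have the same final blossoms in $\Search(z)$ as in $\Search(v)$.
\item[(b)] An edge $zx$ is allowed if and only if $x\in K(z')$ for some $z'$ in
the SCC of $z$. In this case $z$ and $z'$ lie in the same elementary component.
\end{itemize}
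\end{lemma}

\para{Rooted Graphs and Classes.}
We call $G$ \emph{rooted at $r$} if from every vertex some alternating path
that starts with a matching edge reaches $r$ or $\bar r$. The \emph{root
component} $R$ is the elementary component of $r$. The \emph{classes} are the
sets $Z(v)$ with $v\in R$. An elementary graph is rooted at each of its
vertices, since $X(Z(v))=V$ for all $v$, and its classes form the canonical
partition.

\begin{lemma}[Classes]\label{lem:classes}
Let $G$ be rooted, let $S$ be a class, and let $\hat S$ be the union of $S$ and
the even components of $G-S$.
\begin{itemize}
\item[(a)] $R\subseteq X(Z)$ for every barrier $Z$.
\item[(b)] The core of $S$ is strongly connected, and the classes
partition~$R$.
\item[(c)] Every barrier that meets $\hat S$ is contained in $\hat S$.
\item[(d)] Every vertex outside $R$ lies in an even component of $G-S'$ for
some class~$S'$.
\item[(e)] $G-K(s)$ is connected for every $s\in S$.
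\end{itemize}
\end{lemma}

\para{Shrinking.}
Take disjoint nonempty vertex sets, each left by at most one edge of $M$. To
\emph{shrink} them, replace each set by a clique on two vertices if its size is
even, and on three vertices if it is odd. All other vertices are \emph{real}.
Every edge that leaves a set is replaced by all edges between the images of its
ends. The matching $M$ induces a perfect matching of the new graph.

\begin{lemma}[Shrinking]\label{lem:shrink}
Let $H$ be obtained from a rooted graph $G$ by shrinking.
\begin{itemize}
\item[(a)] Let $Z\neq\emptyset$ consist of real vertices. Suppose $G-Z$ has
$|Z|-1$ odd components, each of which contains or avoids every shrunk set. Then
$Z$ is a barrier of~$H$.
\item[(b)] For real $v$, the final inner vertices of $\Search(v)$ in $H$ are
real and form a barrier of $G$.
\item[(c)] If moreover $v$ lies in a class $S$, this search labels the image of
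every vertex of $R$, and the real vertices of $R\setminus S$ become outer. If
$S$ consists of real vertices and is a barrier of $H$, all of $S$ ends up inner.
\end{itemize}
\end{lemma}

\para{Reporting Barriers.}
In Sections~\ref{sec:lock}--\ref{sec:rooted} the graph is rooted. Our procedures
\emph{report} barriers of $G$. The \emph{groups} are the parts of the finest
partition of $V$ in which every reported barrier lies within one part. A class
is \emph{found} if it lies within one group.

\section{Lock-Step Search for Barriers}\label{sec:lock}

In this section we mark $O(\sqrt n)$ vertices and find every class that has all
marked vertices in one of its odd components.

\para{Lock-Step Search.}
Procedure \textsc{Lock-Step} runs at most $n$ searches, each with its own tree.
\begin{enumerate}
\item In each round, every running search scans one edge.
\item For each directed edge $(x,y)$, it keeps a list of the running searches
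that have scanned $xy$ from $x$.
\item As soon as a list has $\theta$ entries, it \emph{marks} $x$ and
\emph{cancels} these $\theta$ searches.
\item A search with nothing left to scan \emph{finishes}. Cancelled and
finished searches are removed from all lists.
\end{enumerate}
Each mark cancels $\theta$ searches, so there are few marks. Lock-step execution
keeps the total cost low, because many searches cannot all run for long without
colliding.

\para{Guarded Searches.}
Let $v$ and $s_0$ be different vertices of one class. A search from $v$ can
enter $K(s_0)$ only through the base edge. We do not know this edge, but it
lies on the path that the search took to any vertex of $K(s_0)$. A second
search therefore advances along that path only when it has to.

Let $Q=p_0,q_0,p_1,q_1,\dots,p_k,q_k$ be an alternating path with $p_0=v$ and
$q_j=\bar p_j$. The \emph{guarded search} along $Q$ is $\Search(v)$ with three
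changes.
\begin{enumerate}
\item Its initial tree is $Q$, with all $p_j$ inner and all $q_j$ outer.
\item It keeps an index $h$, initially $1$. It scans from all outer vertices
except the $q_j$ with $j\ge h$.
\item Before it processes a scanned edge that leads to $p_j$, it sets
$h\gets\max(h,j)$. Before it processes one that leads to $q_j$, it sets
$h\gets\max(h,j+1)$.
\end{enumerate}
If it finishes, it reports its inner vertices other than the $p_j$ with $j>h$.

\para{Algorithm \textsc{Local}.}
First run $\Search(v)$ for all $v\in V$ by \textsc{Lock-Step}. A search that
finishes reports $Z(v)$. For a search that is cancelled when $x$ is marked, let
$Q$ be $v$ followed by its even path to $x$. Then run the guarded searches
along all these paths by \textsc{Lock-Step}. The following result is proved in
Appendix~\ref{app:lock}.

\begin{theorem}[Lock-Step Search]\label{thm:lock}
Algorithm \textsc{Local} takes $O(m\sqrt n\log^2 n)$ time, marks at most
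$2\sqrt n$ vertices, and reports only barriers. It finds every class $S$ for
which one odd component of $G-S$ contains all marked vertices.
\end{theorem}

\section{Classes that Separate Terminals}\label{sec:sep}

In this section we find the remaining classes. The proofs are in
Appendix~\ref{app:sep}.

\para{Terminals and Links.}
Start with $U=\{r,\bar r\}$. While some marked vertex $v$ is outside $U$, take
an alternating path from $v$ that starts with a matching edge and ends at its
first vertex $u\in U$, and add it to $U$. The set $T$ of \emph{terminals}
consists of $r$, the marked vertices, the ends $u$, the ends of every
$\theta$-th matching edge of each path, and the mates of all these vertices.

Cutting the paths at the terminals gives the \emph{links}. A link is an
alternating path between two terminals that starts and ends with a non-matching
edge and has no terminal in its interior. The links join the matching edges
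inside $T$ into a tree. There are $O(\sqrt n)$ terminals and links. The
interiors of the links are disjoint and have at most $2\theta$ vertices each.
The construction needs one search per marked vertex.

\para{Open and Sealed Links.}
A class $S$ is \emph{separating} if $S\cap T=\emptyset$ and at least two
components of $G-S$ contain terminals. A link directed from $t$ to $t'$ is
\emph{open} for $S$ if $t$ and $t'$ lie in different components and the link
first enters $S$ by a non-matching edge. A link is \emph{sealed} for $S$ if
every component that contains a terminal is odd and has its base edge on this
link.

\begin{lemma}[Dichotomy]\label{lem:dich}
Every separating class has an open link or a sealed link.
\end{lemma}

We do not know which case occurs, so we run both of the following algorithms on
every link.

\bpara{Sealed Links.}
For a link $\sigma$ with interior $W$, let $O_\sigma$ be the set of vertices
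that can be reached from a terminal by an even path in $G-W$. If $\sigma$ is
sealed for $S$, then $O_\sigma$ avoids $S$. Moreover, each vertex is missing
from $O_\sigma$ for at most one link, so shrinking $O_\sigma$ leaves graphs of
total size $O(m)$. Algorithm \textsc{Sealed} shrinks the components of
$G[O_\sigma]$. In the resulting graph it runs $\Search(w)$ for every $w\in W$
and reports the inner vertices.

\begin{theorem}[Sealed Links]\label{thm:sealed}
Over all links, Algorithm \textsc{Sealed} takes $O(m\sqrt n\log n)$ time. It
reports only barriers and finds every separating class that has a sealed link.
\end{theorem}

\bpara{Open Links.}
Fix a link directed from $t$ to $t'$. We compute a chain of candidates for the
component that contains $t'$, discard the false candidates, and then compute the
classes of the others.

\para{Depth-First Search along the Link.}
A call $\Visit(s)$ labels $s$ inner and creates the blossom $B=\{\bar s\}$.
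While some $x\in B$ has an edge $xy$ not yet scanned from $x$, it scans that edge.
\begin{itemize}
\item If $y$ is unlabelled, it calls $\Visit(y)$, with $y$ as a child of $B$.
\item If $y$ lies in a blossom that is a proper descendant of $B$, it merges the
tree path to that blossom into $B$.
\end{itemize}
Let $B(s)$ be the value of $B$ on return. These blossoms form a laminar family.
We call $\Visit(\bar t)$ and scan the edges of the link first, in their order.

\begin{lemma}[Candidates]\label{lem:dfs}
Let the link be open for the separating class $S$. Then $t'\in K(s')=B(s')$ for
some $s'\in S$. Every $B(s'')\supsetneq K(s')$ contains a set $S'\subseteq S$
and $|S'|-1$ odd components of $G-S'$, one of which is $K(s')$.
\end{lemma}

\para{Algorithm \textsc{Open}.}
Every call of $\Search$ below reports its inner vertices.
\begin{enumerate}
\item \emph{Chain.} Let $B_1\subsetneq\dots\subsetneq B_q$ be the blossoms $B(s)$
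that contain $t'$, and put $B_{q+1}=V$.

\item \emph{Filter.} For each $B_i=B(s)$, shrink $B_i$ and $V\setminus B_{i+1}$
and run $\Search(s)$. \emph{Keep} $B_i$ if its clique is a final blossom by
itself. If $B_i$ is kept and the other clique is labelled, define the
\emph{side} of $B_i$ as the preimage of all labelled vertices outside the
blossom of that other clique.

\item \emph{Renumber.} Let $K_1\subsetneq\dots\subsetneq K_p$ be the kept sets,
where $K_i=B(s_i)$, and let $Y_i$ be their sides. Put $K_i=V$ for $i>p$. Let
$H(a,b)$ be obtained from $G$ by shrinking $K_a$ and $V\setminus K_b$.

\item \emph{Short classes.} For each $i\le p$, run $\Search(s_i)$ in $H(i,i+2)$.

\item \emph{Long classes.} For each $k$ with $1<k<p$ for which $Y_k$ is defined,
let $d$ be the largest power of two that divides $k$. Put $a=\max(1,k-d)$ and
$H=H(a,k+d+1)$, and let $Y$ be the image of $Y_k$ in $H$. Find the largest $j$
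with $a\le j<k$ such that $H[Y]-s_j$ has no perfect matching. If there is one,
run $\Search(s_j)$ in $H$.
\end{enumerate}
An empty set is never shrunk. Step~5 is needed because a class may stretch over
many layers of the chain.

\begin{theorem}[Open Links]\label{thm:open}
For one directed link, Algorithm \textsc{Open} takes $O(m\log^2 n)$ time. It
reports only barriers and finds every separating class for which the link is
open.
\end{theorem}

\section{Rooted and Elementary Graphs}\label{sec:rooted}

\bpara{Basic Algorithm.}
Running $\Search(v)$ for every $v$ yields all classes and all allowed edges.
With linear-time set union~\cite{GT85} this takes $O(nm)$ time.

\bpara{Improved Algorithm.}
Algorithm \textsc{Rooted} combines the previous sections.
\begin{enumerate}
\item Run \textsc{Local} and construct the terminals and links.
\item Report $Z(t)$ for every terminal $t$.
\item Run \textsc{Sealed} on every link, and \textsc{Open} on every link in both
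directions.
\item Form the groups and extract the classes from them.
\end{enumerate}
If $G$ is elementary, the groups are exactly the classes. Otherwise a group can
also contain vertices of even components, and Step~4 removes them. This step
and the proofs are given in Appendix~\ref{app:rooted}.

\begin{theorem}[Rooted Graphs]\label{thm:rooted}
Algorithm \textsc{Rooted} computes the root component of a rooted graph, its
classes and its allowed edges deterministically in $O(m\sqrt n\log^2 n)$ time.
\end{theorem}

\begin{corollary}[Elementary Graphs]\label{cor:elem}
In deterministic time $O(m\sqrt n\log^2 n)$ one can decide whether a graph is
elementary, matching covered, bicritical or a brick, and compute its canonical
partition if it is elementary.
\end{corollary}

\section{General Graphs}\label{sec:general}

\para{Splitting into Rooted Pieces.}
To \emph{split} $G$ at $v$, compute $Z=Z(v)$ and the SCCs of its core.
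Lemma~\ref{lem:core} then decides all edges at $Z$. For $z\in Z$, the
\emph{piece} $P_z$ consists of $G[K(z)]$ and the vertex $z$, which is joined to
every vertex of $K(z)$ that has an allowed edge to $Z$. The piece is rooted
at~$z$, because $K(z)$ is a blossom. Every perfect matching has exactly one edge
leaving $K(z)$. Hence an edge inside $K(z)$ is allowed in $G$ if and only if it
is allowed in $P_z$. An edge of $G-X(Z)$ is allowed in $G$ if and only if it is
allowed in $G-X(Z)$.

It follows that running \textsc{Rooted} on the pieces yields every elementary
component that meets $Z(v)$, with its allowed edges. Removing components in an
arbitrary order could take linearly many rounds. The next lemma shows that
random choices avoid this.

\begin{lemma}[Blossoms and Components]\label{lem:heavy}
If the base of a blossom $B$ lies in the elementary component $A$, then $Z(v)$
meets $A$ for every $v\in B$.
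\end{lemma}

\para{Algorithm \textsc{Allowed}.}
Graphs with at most eight vertices are solved directly. For larger graphs do
the following.
\begin{enumerate}
\item Draw $2\lceil\log_2 n\rceil$ vertices independently and uniformly. For
each drawn vertex $v$, compute the elementary components of $G$ that meet
$Z(v)$, with their allowed edges.
\item Delete these components. While vertices remain, split at any vertex $v$,
set the pieces aside, and delete $X(Z(v))$.
\item If some piece has more than $n/2+1$ vertices, restart this call.
Otherwise recurse on the pieces.
\end{enumerate}
The lemma and the following result are proved in Appendix~\ref{app:general}.

\begin{theorem}[Allowed Edges]\label{thm:general}
Algorithm \textsc{Allowed} always returns exactly the allowed edges. Its
expected running time is $O(m\sqrt n\log^3 n)$.
\end{theorem}

\begin{remark}
The edges that lie in some \emph{maximum} matching of an arbitrary graph can be
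found within the same bound. Let $D$ be the set of vertices missed by some
maximum matching. Every edge at $D$ qualifies. By the Gallai--Edmonds
theorem~\cite{LP86}, every maximum matching matches $N(D)$ into $D$ and matches
$G-D-N(D)$ perfectly. So it remains to apply Theorem~\ref{thm:general} to
$G-D-N(D)$.
\end{remark}

\section{Conclusion}

We have shown that the allowed edges and the canonical partition of a general
graph can be computed in $\tilde O(m\sqrt n)$ time. We do not reach the linear
time that is possible for bipartite graphs once a matching is given, and a
near-linear bound remains open. Two further questions are whether the sampling
in Algorithm \textsc{Allowed} can be removed, and whether ear decompositions of
matching covered graphs can be computed within the same bound.

\begin{thebibliography}{99}
\bibitem{CC05} de Carvalho, M.H., Cheriyan, J.: An $O(VE)$ algorithm for ear
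decompositions of matching-covered graphs. ACM Trans. Algorithms 1 (2005)
\bibitem{CHLOT18} Chatterjee, K., Henzinger, M., Loitzenbauer, V., Oraee, S.,
Toman, V.: Symbolic algorithms for graphs and Markov decision processes with
fairness objectives. In: CAV (2018). arXiv:1804.00206
\bibitem{CHILP17} Chechik, S., Hansen, T.D., Italiano, G.F., Loitzenbauer, V.,
Parotsidis, N.: Faster algorithms for computing maximal 2-connected subgraphs in
sparse directed graphs. In: SODA (2017)
\bibitem{Che97} Cheriyan, J.: Randomized $\tilde O(M(|V|))$ algorithms for
problems in matching theory. SIAM J. Comput. 26 (1997)
\bibitem{Edm65} Edmonds, J.: Paths, trees, and flowers. Canad. J. Math. 17 (1965)
\bibitem{Gab76} Gabow, H.N.: An efficient implementation of Edmonds' algorithm
for maximum matching on graphs. J. ACM 23 (1976)
\bibitem{Gab17} Gabow, H.N.: The weighted matching approach to maximum
cardinality matching. Fundam. Inform. 154 (2017)
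\bibitem{GKT01} Gabow, H.N., Kaplan, H., Tarjan, R.E.: Unique maximum matching
algorithms. J. Algorithms 40 (2001)
\b%
ibitem{GT85} Gabow, H.N., Tarjan, R.E.: A linear-time algorithm for a special
case of disjoint set union. J. Comput. Syst. Sci. 30 (1985)
\bibitem{GT91} Gabow, H.N., Tarjan, R.E.: Faster scaling algorithms for general
graph-matching problems. J. ACM 38 (1991)
\bibitem{HT96} Henzinger, M., Telle, J.A.: Faster algorithms for the nonemptiness
of Streett automata and for communication protocol pruning. In: SWAT (1996)
\bibitem{HT73} Hopcroft, J.E., Tarjan, R.E.: Dividing a graph into triconnected
components. SIAM J. Comput. 2 (1973)
\bibitem{Kit12} Kita, N.: A partially ordered structure and a generalization of
the canonical partition for general graphs with perfect matchings. In: ISAAC (2012)
\bibitem{LP86} Lov\'asz, L., Plummer, M.D.: Matching Theory. North-Holland (1986)
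\bibitem{MV80} Micali, S., Vazirani, V.V.: An $O(\sqrt{|V|}\,|E|)$ algorithm for
finding maximum matching in general graphs. In: FOCS (1980)
\bibitem{OAI26} OpenAI: Almost-linear-time maximum-cardinality matching in general
graphs. Preprint, github.com/openai/math (2026)
\bibitem{RV89} Rabin, M.O., Vazirani, V.V.: Maximum matchings in general graphs
through randomization. J. Algorithms 10 (1989)
\bibitem{Reg99} R\'egin, J.-C.: The symmetric alldiff constraint. In: IJCAI (1999)
\bibitem{Tas12} Tassa, T.: Finding all maximally-matchable edges in a bipartite
graph. Theor. Comput. Sci. 423 (2012)
\end{thebibliography}

\clearpage
\section*{Appendix}
\appendix

\section{Details of Section~\ref{sec:def}: Basic Concepts}\label{app:def}

\begin{proof}[of Lemma~\ref{lem:oneway}]
(a) The path continues from $Z$ along a matching edge, which is the base edge of
an odd component. No other matching edge leaves that component, so the path can
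return to $Z$ only by a non-matching edge. The claim follows by induction.

(b) If the blossom is not inside $C$, it contains some $z\in Z$. Its even path
from the base to $z$ enters $z$ by a matching edge. By (a), the first entry of
this path into $Z$ is also by a matching edge, which is the base edge of $C$.
\qed
\end{proof}

\begin{proof}[of Lemma~\ref{lem:core}]
(a) Let $x\in K(z')$ with $z'$ reachable from $z$. Concatenating even paths
inside the blossoms along a core path gives an even path from $\bar z$ to $x$ in
$G-z$. Conversely, by Lemma~\ref{lem:oneway}(a), every even path from $\bar z$ in
$G-z$ follows core arcs and ends in a blossom. So the outer vertices of
$\Search(z)$ are those in the blossoms of the vertices reachable from $z$. The
final blossoms are the components of this set, and the inner vertices are its
neighbours.

(b) The first claim follows from (a). For the second, let $z\ne z'$ and let $M'$
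be a perfect matching that contains $zx$. Each of $M$ and $M'$ has exactly one
edge leaving $K(z')$. So the cycle of $M\triangle M'$ through $zx$ contains
$z'\bar z'$, and all its edges are allowed.
\qed
\end{proof}

\begin{proof}[of Lemma~\ref{lem:classes}]
(a) An alternating path that starts in $Z$ with a matching edge stays in $X(Z)$.
So $r\in X(Z)$, and no allowed edge leaves $X(Z)$.

(b) Let $S=Z(v)$ with $v\in R$, and let $s\in S$. By (a), $v\in X(Z(s))$. By
Lemma~\ref{lem:core}(a), this means that $v$ is reachable from $s$. So the core
is strongly connected and $Z(s)=S$. Hence distinct classes are disjoint, and
$S\subseteq R$ by Lemma~\ref{lem:core}(b).

(c) Let $x\in\hat S$ and let $w$ lie in an odd component. It suffices to show
that $G-x-w$ has a perfect matching. For $x\in S$ this holds because $Z(x)=S$.
Otherwise follow an alternating path from $x$ to $\{r,\bar r\}$, starting with a
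matching edge, up to its first vertex $s\in S$. It enters $s$ by a non-matching
edge. Continue with $s\bar s$ and an even path inside $X(S)\setminus\{s\}$ to $w$.

(d) From $x\notin R$, follow such a path up to its first vertex $s\in R$, and let
$S'$ be the class of $s$. The last edge is not allowed, and its other end is not
in $S'$. By Lemma~\ref{lem:core}(b), that end lies in an even component of
$G-S'$. So does $x$.

(e) Every vertex of $S$ reaches $s$ in the core without using an arc out of $s$.
So $S$ lies in one component of $G-K(s)$. Every component of $G-S$ has a
neighbour in $S$, because a rooted graph is connected.
\qed
\end{proof}

\begin{proof}[of Lemma~\ref{lem:shrink}]
(a) The images of the given components are odd components of $H-Z$.

(b) Suppose a clique vertex $c$ ends up inner, and let $x$ be the outer vertex
from which it was labelled. Then $x$ and the mate $\bar c$ lie in different final
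blossoms. If $\bar c$ is in the same clique, it is adjacent to $x$, which is
impossible. Otherwise the other two vertices of the clique are mates and are
adjacent to $\bar c$. So one of them is outer. It is adjacent to $\bar c$, and it
is adjacent or equal to $x$, which is again impossible.

Thus the inner set $Z$ is real. The preimage of each of the $|Z|$ blossoms is an
odd set whose neighbours lie in $Z$, so it contains an odd component of $G-Z$.
Hence $Z$ is a barrier of $G$, and the image of $X(Z)$ is labelled.

(c) The first claim now follows from Lemma~\ref{lem:classes}(a). By
Lemma~\ref{lem:classes}(c) we have $Z\subseteq\hat S$, and $R\cap\hat S=S$, which
gives the second claim. If $S$ is a barrier of $H$, no vertex of $S$ can be
outer.
\qed
\end{proof}

\section{Details of Section~\ref{sec:lock}: Lock-Step Search}\label{app:lock}

\begin{proof}[of Theorem~\ref{thm:lock}]

\bpara{Running time and marks.}
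A call of \textsc{Lock-Step} marks at most $n/\theta$ vertices. Let
$L_1\ge L_2\ge\cdots$ be the numbers of steps of its searches. At the start of
round $L_a$, at least $a$ searches are running, and each is on $L_a-1$ lists.
There are $2m$ lists, each with fewer than $\theta$ entries. So
$L_a\le 1+2m\theta/a$, and $\sum_aL_a=O(m\theta\log n)$. Each step costs
$O(\log n)$ amortized time. The paths $Q$ are charged to the first call.

\bpara{Only barriers are reported.}
Let $Z$ be reported by a guarded search. By the rule for $h$, no scanned edge
leads to a $q_j$ with $j\ge h$ or to a $p_j$ with $j>h$, and these vertices take
part in no merge. Every other outer vertex has scanned all its edges. So the
blossom below each vertex of $Z$ other than $p_h$ has all its neighbours in $Z$.
This gives at least $|Z|-1$ odd components of $G-Z$.

\bpara{Confinement.}
Let all marked vertices lie in $K_0=K(s_0)$ with $s_0\in S$, and let
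$v\in S\setminus\{s_0\}$. If $\Search(v)$ finishes, it reports $S$. Otherwise its
path $Q$ ends in $K_0$. By Lemma~\ref{lem:oneway}(a), $Q$ enters $K_0$ only
through the base edge. So $s_0=p_i$ for some $i\ge1$, and the vertices of $Q$ in
$K_0$ are exactly those from $q_i$ on. By the same lemma, no vertex of $S$ ever
becomes outer in the guarded search.

We claim that throughout the guarded search $h\le i$, and that the only labelled
vertices of $K_0$ are those of $Q$, which remain unmerged. This holds initially.
While it holds, edges are scanned only from vertices outside $S\cup K_0$. Such an
edge does not lead into $K_0$, so $h\le i$ is preserved. A merge involves only
blossoms above the two ends of the edge, so it does not involve $q_i$ or its
descendants. A newly labelled inner vertex is not $s_0$, so its mate is outside
$K_0$. This proves the claim.

\bpara{The class is found.}
A search is cancelled only if it has scanned from a vertex that becomes marked.
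By the claim, the guarded search from $v$ therefore finishes, and it reports a
barrier $Z\ni v$. By Lemma~\ref{lem:classes}(c), $Z$ avoids $K(v)$. The blossom
below $v$ is a component of $G-Z$ that avoids $S$, so it equals $K(v)$. Hence
$N(K(v))\subseteq Z$, and $v$ is in one group with all its successors in the core.
This holds for all $v\ne s_0$, and every vertex of the core reaches $s_0$.
\qed
\end{proof}

\section{Details of Section~\ref{sec:sep}: Separating Classes}\label{app:sep}

\begin{proof}[of Lemma~\ref{lem:dich}]
Since $S\cap T=\emptyset$, every terminal lies in the same component as its mate.
Form a multigraph whose nodes are the components that contain terminals, and whose
edges are the links between different components. It is connected and has at least
two nodes. Suppose no link is open in either direction. Then each of these links
contains the base edges of both its end components. A component has at most one
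base edge, and this edge lies on at most one link. So all degrees are at most one,
and the multigraph is a single edge. That link is sealed.
\qed
\end{proof}

\subsection{Sealed Links}

\begin{proof}[of Theorem~\ref{thm:sealed}]
To compute $O_\sigma$, contract $T$ in $G-W$ to one unmatched vertex and search
from it. The outer vertices give $O_\sigma$. A final blossom that does not contain
the contracted vertex is a component of $G[O_\sigma]$ left by one edge of $M$. The
remaining blossom expands to components left by no edge of $M$. So shrinking is
defined. Call the result $H_\sigma$.

\bpara{Correctness.}
Only barriers are reported, by Lemma~\ref{lem:shrink}(b). Let $\sigma$ be sealed
for $S$. An even path in $G-W$ from a terminal cannot use the base edge of the
component in which it starts. By Lemma~\ref{lem:oneway}(a), it does not end in $S$.
So every component of $G[O_\sigma]$ lies in a component of $G-S$, and $S$ is a
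barrier of $H_\sigma$. The set $W$ contains a base edge and hence some $w\in S$. By
Lemma~\ref{lem:shrink}(c), $\Search(w)$ reports a superset of $S$.

\bpara{Running time.}
We show that each vertex $y$ is missing from $O_\sigma$ for at most one link. The
set $U$ consists of $T$ and the interiors of the links. Since $G$ is rooted, there
is an even path to $y$ from some $u\in U$ that has no other vertex in $U$. If
$u\in T$, then $y\in O_\sigma$ for all $\sigma$. Otherwise $u$ is in the interior of
a link $\sigma'$, and one of the two parts of $\sigma'$ is an even path from a
terminal to $u$. Then $y\in O_\sigma$ for all $\sigma\ne\sigma'$.

The graph $H_\sigma$ has size $O(1+\vol(V\setminus O_\sigma))$, because $G$ is
connected and the shrunk sets are pairwise non-adjacent. These sizes sum to $O(m)$.
Each $H_\sigma$ is searched at most $2\theta$ times and is built in $O(m\log n)$
time.
\qed
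\end{proof}

\subsection{Open Links}

\begin{proof}[of Lemma~\ref{lem:dfs}]
We first prove a known property of this search order~\cite{GT91,Gab17}:
\begin{quote}
$(*)$ When $\Visit(s)$ returns, no edge joins two different blossoms below~$s$.
\end{quote}
Let $x$ and $y$ be adjacent outer vertices below $s$. Their edge has been scanned
from both ends, say from $y$ second, by the call $\Visit(u)$. The vertex $y$ was
labelled during this call, and $y\ne u$. It was labelled no later than by the scan
from $x$. So $\Visit(u)$ was already active at the scan from $x$. Hence $x$ lies
below $u$, and after the second scan $x$ and $y$ are in one blossom.

\bpara{Components become blossoms.}
Let $C$ be the component of $G-S$ that contains $t$, and let $a$ be the first vertex
of the link in $S$. Before $\Visit(a)$, only vertices of $C$ are labelled. During
$\Visit(a)$, no vertex of $S$ becomes outer, by Lemma~\ref{lem:oneway}(a). Let $S_a$
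be the set of those $s\in S$ with $K(s)\ne C$ that are visited during $\Visit(a)$,
including $a$ itself if $K(a)\ne C$.

Let $s\in S_a$. When $\Visit(s)$ starts, $K(s)$ is unlabelled, since it can be
entered only through $s\bar s$ or from an outer vertex of $S$. Let $I$ be the set of
inner vertices in $K(s)$ when the call returns. The blossoms directly below $s$ and
the vertices of $I$ avoid $S$, so they lie in $K(s)$. By $(*)$, they are $|I|+1$ odd
components of $G[K(s)]-I$. If some $x\in I$ existed, $G[K(s)]-x$ would have no perfect
matching. So $I=\emptyset$ and $B(s)=K(s)$. All neighbours of $K(s)$ have then been
visited. Each lies in $S_a$ or is the vertex $s_C$ with $K(s_C)=C$, if that vertex
exists.

By Lemma~\ref{lem:oneway}(a), the link enters the component of $t'$ through a base
edge $s'\bar s'$. The search follows the link first, so $s'\in S_a$. This proves the
first claim.

\bpara{Larger blossoms.}
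Let $B(s'')\supsetneq K(s')$. This blossom has a different base, so it contains $s'$.
Since $s'$ is not outer during $\Visit(a)$, the vertex $s''$ is a proper ancestor of
$a$. So the base of $B(s'')$ lies on the link before $a$, and hence in $C$. By
Lemma~\ref{lem:oneway}(b), $C$ is odd and $s_C\in B(s'')$.

If $s\in S_a$ and $K(s)$ has a neighbour in $B(s'')$, then $(*)$ shows that $B(s'')$
contains $K(s)$, and hence also $s$. Every vertex of $S_a$ reaches $s_C$ in the core
through vertices of $S_a$. By induction along these paths, $B(s'')$ contains
$S'=S_a\cup\{s_C\}$ and all $K(s)$ with $s\in S_a$.
\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:open}]
Exactly one edge of $M$ leaves a blossom or its complement, so all shrinkings are
defined. If $B(s)\subsetneq B(s'')$, then $s\in B(s'')\setminus B(s)$, so all searches
start at real vertices. By Lemma~\ref{lem:shrink}(b), only barriers are reported.

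Let the link be open for $S$, and let $K(s')$ be as in Lemma~\ref{lem:dfs}. If
$K(s')=B_q$, then Step~2 shrinks only $K(s')$, and it finds $S$ by
Lemma~\ref{lem:shrink}(a) and~(c). From now on assume $K(s')\ne B_q$.

\bpara{The filter keeps $K(s')$.}
Apply Lemma~\ref{lem:dfs} to the next blossom of the chain. The resulting set $S'$
contains $N(K(s'))$, and in particular $s'$. By Lemma~\ref{lem:shrink}(a), it is a
barrier of the graph used for $K(s')$ in Step~2. So no neighbour of the clique of
$K(s')$ becomes outer, and $K(s')$ is kept. Say $K(s')=K_i$, so that $s'=s_i$.

\bpara{Later kept sets belong to classes.}
Let $i\le k\le p$. Then $K_k$ contains $\bar s_i\in R$. If $s_k\notin R$, then by
Lemmas~\ref{lem:classes}(d) and~\ref{lem:oneway}(b), $K_k$ would lie in an even
component of some class, and so would avoid $R$. Hence $s_k\in R$. Let $S_k$ be its
class. Since $K_k$ is a blossom with base $\bar s_k$, it avoids $S_k$. In particular
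$S_k\ne S$ for $k>i$, because $s_i\in K_k$.

\bpara{Short classes.}
Let $e$ be the least index with $S\subseteq K_e$. For all $a\le i$ and $b\ge e$, the
sets $K_a$ and $V\setminus K_b$ avoid $S$. They are connected or empty, by
Lemma~\ref{lem:classes}(e) for the second set. Here we use that a kept set $K_b$ with
$b\ge i$ equals $K(s_b)$, since all its neighbours lie in a barrier together with
$s_b$. So $S$ is a barrier of $H(a,b)$, and $\Search(s_i)$ in $H(a,b)$ finds $S$. If
$e\le i+2$, Step~4 performs such a search.

\bpara{Long classes.}
Let $e\ge i+3$. Choose $k\in[i+1,e-2]$ divisible by the largest possible power of two,
say $d$. Both $k-d$ and $k+d$ are divisible by $2d$, so $k-d\le i$ and $k+d+1\ge e$.
Thus $S$ is a barrier of the graph $H$ of Step~5. It remains to show that this step is
executed for $k$ and selects $j=i$.

Since $k+1<e$, there is a vertex $w\in S\setminus K_{k+1}$. When Step~2 treated $K_k$,
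the vertex $w\in R$ lay in the shrunk complement. By Lemma~\ref{lem:shrink}(c), the
clique of that complement was labelled, so $Y_k$ is defined, and
$K_k\subseteq Y_k\subseteq K_{k+1}$. By construction, its image $Y$ in $H$ consists of
a set $Z\ni s_k$ of real vertices and $|Z|-1$ disjoint odd sets whose neighbours all lie
in $Z$. One of these odd sets is the image $K$ of $K_k$. Both $Y$ and its complement in
$H$ are odd, and only vertices of $Z$ have neighbours in that complement.

Let $x\in R\setminus S_k$ be real. By Lemma~\ref{lem:shrink}(c), $H-s_k-x$ has a perfect
matching. We use this twice.
\begin{enumerate}
\item[(1)] Take $x=w$. The $|Z|-1$ odd sets use up $Z\setminus\{s_k\}$. So $H-Y-w$ has a
perfect matching.
\item[(2)] Take $x=s_i\in K$. The other $|Z|-2$ odd sets and the complement of $Y$ use up
$Z\setminus\{s_k\}$. So $H[K]-s_i$ has a perfect matching.
\end{enumerate}
Since $s_i$ and $w$ lie in the barrier $S$, the graph $H-s_i-w$ has no perfect matching.
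By~(1), $H[Y]-s_i$ has none either. So Step~5 selects some $j\ge i$.

Suppose $j>i$. Then $w\in R\setminus S_j$, so $H-s_j-w$ has a perfect matching $M'$ by
Lemma~\ref{lem:shrink}(c). The graph $H[Y]-s_j$ has even order and no perfect matching,
so at least two edges of $M'$ leave $Y$. They start in $Z$. The $|Z|-2$ odd sets other
than $K$ use up the rest of $Z$. Since $s_j\in K$, it follows that $M'$ matches
$K\setminus\{s_j\}$ internally. Replace this part of $M'$ by the matching from~(2). The
result is a perfect matching of $H-s_i-w$, a contradiction. Hence $j=i$.

\bpara{Running time.}
The depth-first search takes $O(m\log n)$ time. For each of the two chains, compute in
linear time the first member that contains each vertex. Also compute, for each member,
the last layer that contains one of its neighbours. This tells us whether the two cliques
of a shrunk graph are adjacent. Each shrunk graph can then be built in time linear in the
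volume of its real vertices.

In Steps~2 and~4, every vertex is real in $O(1)$ graphs. In Step~5, this holds for each
of the $O(\log n)$ values of $d$. The induced matching misses exactly one vertex of
$H[Y]$. One search in $H[Y]$ from that vertex finds all $x$ for which $H[Y]-x$ has a
perfect matching. So we run $O(1)$ searches per graph, on graphs of total size
$O(m\log n)$.
\qed
\end{proof}

\section{Details of Section~\ref{sec:rooted}: Rooted Graphs}\label{app:rooted}

\begin{proof}[of Theorem~\ref{thm:rooted}]

\bpara{Every class is found.}
A class that contains a terminal is found in Step~2. A separating class is found in
Step~3, by Lemma~\ref{lem:dich} and Theorems~\ref{thm:sealed} and~\ref{thm:open}. For any
other class, one component contains all terminals. This component contains $r$, so it is
odd, and Theorem~\ref{thm:lock} applies. There are $O(\sqrt n)$ terminals and links, so
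Steps~1--3 take $O(m\sqrt n\log^2 n)$ time. The groups are the connected components of the
hypergraph of reported barriers and are computed within the same bound.

\bpara{Extracting the classes.}
By Lemma~\ref{lem:classes}(c), the group $\Gamma$ of a class $S$ satisfies
$S\subseteq\Gamma\subseteq\hat S$. So for $s\in S$, the set $K(s)$ is the component of
$G-\Gamma$ that contains $\bar s$.

For every group $\Gamma$, we partition the edges leaving $\Gamma$ according to the
component of $G-\Gamma$ that they enter. This is a standard offline connectivity problem.
Number the groups. Each edge is present in $G-\Gamma$ for all but at most two groups, that
is, during at most three intervals of numbers. Store the intervals in a segment tree and
traverse it with a union-find structure that supports undoing. This takes $O(m\log^2 n)$
time.

Given $v\in R$, we can now traverse the core from $v$, which yields its class $S$. By
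Lemma~\ref{lem:core}(b), the allowed edges at $S$ are those that enter some $K(s)$ with
$s\in S$. This costs $O(\vol(S))$ time. We start at $r$ and continue along allowed edges,
which yields all of $R$.
\qed
\end{proof}

\begin{proof}[of Corollary~\ref{cor:elem}]
Choose any vertex $r$, contract $r\bar r$ to an unmatched vertex, and search from it. The
graph is rooted at $r$ if and only if all vertices become outer. If it is not rooted, it is
not elementary. Otherwise apply Theorem~\ref{thm:rooted}. The graph is elementary if and
only if $R=V$, and the classes then form the canonical partition. It is matching covered if
and only if it is elementary and all edges are allowed. It is bicritical if and only if it
is elementary and all classes are singletons. For bricks we also test 3-connectivity in
linear time~\cite{HT73}.
\qed
\end{proof}

\section{Details of Section~\ref{sec:general}: General Graphs}\label{app:general}

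\begin{lemma}[Separating Components]\label{lem:separate}
For any two elementary components there is a barrier $Z$ such that exactly one of them lies
in $X(Z)$.
\end{lemma}

\begin{proof}
We use induction on $n$. Choose $v$ with $|Z(v)|$ minimum. By Lemma~\ref{lem:core}, its core
is strongly connected, and $Z(v)$ lies in one elementary component. Let $A$ be one of the two
given components that differs from this one.

We first find a barrier $Z'$ with $A\cap X(Z')=\emptyset$. If $A$ avoids $X(Z(v))$, take
$Z'=Z(v)$. Otherwise $A\subseteq K(z)$ for some $z\in Z(v)$. All edges leaving $K(z)$ are
allowed, so $P_z$ is $G$ with $V\setminus K(z)$ contracted to $z$. The set $A$ is an
elementary component of $P_z$ other than the root component. By Lemma~\ref{lem:classes}(d),
it lies in an even component of $P_z-Z'$ for some class $Z'$ of $P_z$. The class of $z$ is
$\{z\}$ and has no even component. So $z\notin Z'$, and $z$ lies in an odd component of
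$P_z-Z'$. Expanding $z$ to the odd set $V\setminus K(z)$ shows that $Z'$ is a barrier of $G$
and that $A$ still lies in an even component.

If the other given component lies in $X(Z')$, we are done. Otherwise both are elementary
components of the smaller graph $G-X(Z')$. Induction gives a barrier $Z''$ of that graph, and
$Z'\cup Z''$ is the required barrier of $G$.
\qed
\end{proof}

\begin{proof}[of Lemma~\ref{lem:heavy}]
Let $b\in A$ be the base of $B$. Reversing the even path from $b$ to $v$ shows that
$\Search(v)$ labels $b$. So $A\subseteq X(Z(v))$. Suppose that $A$ avoids $Z(v)$. Then
$A\subseteq K(z)$ for some $z\in Z(v)$, and the base $\bar z$ lies in an elementary component
$A'\ne A$, because its mate is not in $A$. Since $v\in B\setminus K(z)$,
Lemma~\ref{lem:oneway}(b) gives $\bar z\in B$.

So each of the blossoms $B$ and $K(z)$ contains the base of the other. Apply
Lemma~\ref{lem:separate} to $A$ and $A'$. For the resulting barrier, one of the two bases lies
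in an even component that does not contain the other base. By Lemma~\ref{lem:oneway}(b), its
blossom stays inside that component, a contradiction.
\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:general}]

\bpara{Correctness.}
No allowed edge leaves an elementary component, and deleting a component does not change which
of the remaining edges are allowed. Splitting decides the edges at $Z(v)$ and preserves the
status of all other edges. So the output is correct for all random choices.

\bpara{Running time.}
The pieces created in one execution of Step~2 have at most $m$ edges in total, and the same holds
for a single split in Step~1. By Theorem~\ref{thm:rooted}, Step~1 takes $O(m\sqrt n\log^3 n)$
time. Step~2 takes $O(m\log n)$ time, since each search scans only edges at vertices that are then
deleted.

Call an elementary component \emph{heavy} if it meets $Z(v)$ for more than $n/2$ vertices $v$.
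Step~1 misses a given heavy component with probability at most $n^{-2}$. So with probability at
least $1-1/n$, all heavy components are deleted. By Lemma~\ref{lem:heavy}, every remaining blossom
then has at most $n/2$ vertices, and the call is not restarted. Each call therefore makes $O(1)$
attempts in expectation.

At recursion depth $d$, the graphs have at most $n/2^d+2$ vertices each and at most $m$ edges in
total. The expected costs of the levels are bounded by a geometric series with sum
$O(m\sqrt n\log^3 n)$.
\qed
\end{proof}

\end{document}
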